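\documentclass[letterpaper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\sj}{\mathsf{j}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sw}{\mathsf{w}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Res}{Res}
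\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\hgt}{ht}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{The average size of the $3$-Selmer group of $y^2=x^3+k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the average size of the $3$-Selmer group of the elliptic curves $y^2=x^3+k$, ordered by $|k|$. It is $6.1265\ldots$ for negative $k$ and $4.7088\ldots$ for positive $k$. In every acceptable congruence family it exceeds the average size of the $3$-isogeny Selmer group by exactly $3$. The main step is the equidistribution of the Cassels--Tate pairing, which we prove by writing a sum over pairs of Selmer elements in terms of twisted periods of $\mathrm{PU}(2,1)$ inside $\mathrm{Spin}_8$.
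\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a non-zero integer and let
\[E_k: y^2=x^3+k.\]
There is a $3$-isogeny $\phi:E_k\to E_{-27k}$, with dual $\hat\phi$. Put $\cS(k)=\Sel_{\hat\phi}(E_{-27k})$, so that we have an exact sequence
\begin{equation}\label{exact}
\Sel_\phi(E_k)\longrightarrow \Sel_3(E_k)\longrightarrow \cS(k).
\end{equation}
Bhargava, Elkies and Shnidman \cite{BES} found the average sizes of the two outer groups. Put
\[c_0=\frac{103\cdot229}{2\cdot3^2\cdot7^2\cdot13}\prod_{p\equiv5\ (6)}\frac{(1-p^{-1})(1+p^{-1}+\frac53p^{-2}+p^{-3}+\frac53p^{-4}+p^{-5})}{1-p^{-6}}=2.1265\ldots.\]
By \cite[Theorem 1]{BES}, the average of $\#\Sel_\phi(E_k)$ is $1+c_0$ for $k<0$ and $1+c_0/3$ for $k>0$. In this paper we treat the middle group.

\begin{theorem}\label{MT}
When the curves $E_k$ are ordered by $|k|$, the average of $\#\Sel_3(E_k)$ is $4+c_0$ for $k<0$ and $4+c_0/3$ for $k>0$.
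\end{theorem}

Following \cite{BES}, call a non-empty set of integers \emph{acceptable} if it is defined by a sign condition and by congruences modulo a power of each prime $p$, which for large $p$ exclude only multiples of $p^2$. The \emph{Selmer ratio} of $E_k$ is
\[c(k)=\prod_{p\le\infty}\frac{\#\big(E_{-27k}(\bQ_p)/\phi E_k(\bQ_p)\big)}{\#E_k[\phi](\bQ_p)}.\]

\begin{theorem}\label{MT2}
Over any acceptable set, the average of $\#\Sel_3(E_k)-\#\Sel_\phi(E_k)$ is $3$. If $c(k)$ takes the constant value $c$ on the set, then the average of $\#\Sel_3(E_k)$ is $4+c$.
\end{theorem}

The image of the second map in (\ref{exact}) is the kernel of the Cassels--Tate pairing $\langle\ ,\ \rangle$ on $\cS(k)$. Theorem \ref{MT2} has the following consequence, which applies already when $c=1/3$.

\begin{corollary}\label{cor}
Suppose that $c(k)=c<1$ on an acceptable set. Then for a positive proportion of $k$ in the set the pairing on $\cS(k)$ is non-zero, and so $\Sha(E_{-27k})$ contains $(\bZ/3)^2$.
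\end{corollary}

We deduce these results from a statement about the pairing itself. Let $S$ be a finite set of primes, and for $p\in S$ let $\cK_p$ be a compact open subset of $\bZ_p\setminus\{0\}$. An \emph{elementary family} $\cK$ consists of the integers $k$ of a given sign with $k\in\cK_p$ for $p\in S$ and $p^2\nmid k$ for $p\notin S$. Write $\ee(t)=\exp(2\pi it)$.

\begin{theorem}\label{CT}
Let $\cK$ be an elementary family and let $\varpi\in C_c^\infty(0,\infty)$ be non-negative. Then
\[\sum_{k\in\cK}\varpi\Big(\frac{|k|}X\Big)\sideset{}{^*}\sum_{f,g\in\cS(k)}\ee(\langle f,g\rangle)=o(X),\]
where $*$ restricts to linearly independent pairs. Without the factor $\ee(\langle f,g\rangle)$ the sum is $O(X)$.
\end{theorem}

Bhargava and Shankar \cite{BS} showed that the $3$-Selmer group has average size $4$ over all elliptic curves, by counting ternary cubic forms. The curves $E_k$ correspond to the quartic hypersurface on which the Aronhold invariant vanishes, and their count does not apply there. For the $2$-Selmer group the corresponding hypersurface is a quadric, which was handled with the circle method by Ruth \cite{Ruth} and by Alp\"oge, Bhargava and Shnidman \cite{ABS}. Koymans and Smith \cite{KS} found the distribution of $\Sel_3$ in the cubic twist families $k=k_0s^2$ with $k_0$ fixed, also by controlling the Cassels--Tate pairing. Those families have density zero, and the module $E_k[\phi]$ is constant in each of them. As far as we know, the averages in Theorem \ref{MT} were not previously known to be finite. The bound from (\ref{exact}) leads to the second moment of $3$-torsion in class groups of quadratic fields, for which Heath-Brown and Pierce \cite{HBP} obtained $O(X^{23/18+\ep})$.

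Our method is as follows. An element of $\cS(k)$ is a class of binary cubic forms $f$, and we fibre the sum in Theorem \ref{CT} over the leading coefficient $r$ of $f$. For fixed $r$, the pairs $(f,g)$ are orbits of $H=\mathrm{PU}(2,1)$ on isotropic planes in a quadratic space of dimension eight. The pairing becomes an automorphic character of $H$, which is non-trivial unless $r$ is a cube. The theorem of Einsiedler, Margulis, Mohammadi and Venkatesh \cite{EMMV} then shows that the three values of this character carry asymptotically the same number of planes. To apply that theorem we must control the cusp. We do so by counting pairs consisting of a plane and a short vector in it, starting from the vector.

Several ingredients have earlier sources. Our planes are representations of the Clifford algebra of a binary cubic form, studied by Haile \cite{Hai}. The embedding of $H$ in $\mathrm{Spin}_8$ is classical in the theory of triality \cite{CEKT}. Cubic forms are fibred by their leading coefficient in \cite{BHS}, and a second moment is treated as a first moment over an auxiliary family of forms in \cite{BSS}. The use of equidistribution to compare the lattices in a genus is in the spirit of \cite{EV}.

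Throughout, $\nu$ denotes a place of $\bQ$. We may enlarge $S$ without changing $\cK$, and we assume that it contains all primes below a suitable absolute constant, including $2,3,5,7$. Implied constants may depend on $\cK$, $\varpi$ and $\ep$. Adelic groups carry Tamagawa measure, and $[H]=H(\bQ)\backslash H(\bA)$.

\section{Binary cubic forms and the Cassels--Tate pairing}\label{forms}

Let $F$ be a field of characteristic zero and let $k\in F^\times$. Put $\Delta=-108k$ and $M=E_{-27k}[\hat\phi]$. By \cite[\S\S2--3]{BES}, the $\SL_2(F)$-orbits of binary cubic forms $f$ of discriminant $\Delta$ correspond to the classes in $H^1(F,M)$. The class $[f]$ is the torsor of roots of $f$, and its homogeneous space is
\[C_f: z^3=f(x,y).\]
A class is \emph{soluble} if $C_f(F)\neq\emptyset$, and $\cS(k)$ consists of the everywhere locally soluble classes. If $p\ge5$ and $\ord_p\Delta\in\{0,1\}$, then a class over $\bQ_p$ is soluble if and only if it is unramified. This holds if and only if $f$ is integral on a lattice of covolume one, and that lattice is then unique.

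Suppose that $r=f(1,0)\ne0$. Put $K=F[x]/(f(x,1))=F[\alpha]$ and
\[Z=\ker(\Res_{K/F}\bZ/3\to\bZ/3).\]
Let $P_i=(\alpha_i:1:0)\in C_f(\bar F)$. The map $(n_i)\mapsto\sum n_iP_i$, taken on integral lifts of sum zero, identifies $Z/(\bZ/3)$ with $M$. The signs in such identifications will not matter. For $\chi\in H^1(F,Z)$ we write $\chi_K$ for its image in $H^1(K,\bZ/3)$.

\begin{lemma}\label{brauer}
\begin{enumerate}[{\rm(i)}]
\item Let $F=\bQ_\nu$ and let $[f]$ and $g$ be soluble classes. Then $g$ lifts to some $\chi\in H^1(F,Z)$, and
\[\lambda_\nu(f,\chi)=\inv_\nu\operatorname{cor}_{K/F}(\chi_K,\,x-\alpha y)\]
is independent of the point $(x:y:z)\in C_f(F)$ with $z\neq0$. For $\chi_0\in H^1(F,\bZ/3)$ we have
\begin{equation}\label{shift}
\lambda_\nu(f,\chi+\chi_0)=\lambda_\nu(f,\chi)-\inv_\nu(\chi_0,r).
\end{equation}
\item A class $g\in H^1(\bQ,M)$ which lifts to $Z$ everywhere locally has a global lift $\chi$. If $[f],g\in\cS(k)$, then $\langle [f],g\rangle=\pm\sum_\nu\lambda_\nu(f,\chi)$, with a sign independent of $g$.
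\end{enumerate}
\end{lemma}

\begin{proof}
The obstruction to lifting $g$ is $\pm[f]\cup g\in H^2(F,\bZ/3)$. For $F=\bQ_\nu$ this group vanishes unless $\sqrt{-3}\in F$. In that case $\hat\phi$ is the endomorphism $\sqrt{-3}$, so the soluble classes are isotropic by local duality. Global lifts exist because $\Sha^2(\bQ,\bZ/3)=0$.

The function $(x-\alpha_iy)/(x-\alpha_jy)$ has divisor $3P_i-3P_j$. Adjoining cube roots of these functions therefore gives a torsor over $C_f$ under $(\Res_{K/F}\mu_3)/\mu_3$, the dual of $Z$. Up to sign, its type is the map $Z\to M\subset\operatorname{Pic}\bar C_f$. The cup product of this torsor with $\chi$ is a Brauer class with values $\operatorname{cor}(\chi_K,x-\alpha y)$. Its image in $H^1(F,\operatorname{Pic}\bar C_f)$ is that of $\pm g$ \cite[Theorem 4.1.1]{Sko}. It is thus constant when $g$ is soluble, and the formula in (ii) is Manin's description of the pairing \cite[Theorem 6.2.3]{Sko}. Finally, (\ref{shift}) holds because $x-\alpha y$ has norm $z^3/r$.
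\end{proof}

\section{Parametrizing pairs of classes by isotropic planes}\label{param}

\subsection{The groups $H$ and $G$}
Put $\sj=\sqrt{-3}$. For $r\in F^\times$ and $x\in F^8$ put
\[J_r=\begin{pmatrix}0&1&0\\1&0&0\\0&0&r\end{pmatrix},\qquad
\sw_r(x)=\begin{pmatrix}x_1+\sj x_2&x_3&rx_7+\sj x_6\\ x_4&x_1-\sj x_2&x_5+r\sj x_8\\ x_5/r-\sj x_8&x_7-\sj x_6/r&-2x_1\end{pmatrix}.\]
The $\sw_r(x)$ are the traceless matrices which are self-adjoint for the Hermitian form $J_r$. The split quadratic form
\[Q(x)=\tfrac12\tr\sw_r(x)^2=3x_1^2-3x_2^2+x_3x_4+2x_5x_7+6x_6x_8\]
does not depend on $r$. Let $W$ be the space of matrices $\sw_1(x)$, which we identify with $F^8$. Put
\[G=\mathrm{Spin}(Q),\qquad \tilde H=\mathrm{SU}(J_1),\qquad H=\mathrm{PU}(J_1).\]
The centre of $\tilde H$ is $\bZ/3$. As it has odd order, the conjugation action on $W$ embeds $H$ in $G$. The map $e\mapsto\mathrm{diag}(r,1,1)^{-1}e\,\mathrm{diag}(r,1,1)$ identifies $\mathrm{SU}(J_r)$ with $\tilde H$, and $\sw_r(x)$ with $\sw_1(a(r)x)$, where
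\[a(r)=\mathrm{diag}(1,1,r^{-1},r,1,r^{-1},1,r).\]
We use this identification without comment. The cocharacter $a$ is a coroot, so it lifts to $G$.

Let $\cC\subset\wedge^2W=\operatorname{Lie}G$ be the variety of non-zero $v=e\wedge e'$ for which the plane $\Pi_v=\langle e,e'\rangle$ is totally isotropic. This is the minimal nilpotent orbit; it is irreducible of dimension $10$. Put
\[\sm(v)=[e,e']/\sj,\qquad \cF_v(\xi)=\det(\xi,e\xi,e'\xi),\]
so that $\cF_v$ is a cubic form on column vectors. Let $P_v$ be the characteristic polynomial of $\sm(v)$. We call $v$ \emph{regular} if $P_v$ is separable.

\begin{lemma}\label{orbits}
Let $v$ be regular, and define $Z$ and $M$ using the algebra $F[x]/(P_v)$. Over $\bar F$ the points $v'$ with $P_{v'}=P_v$ form one orbit. The stabilizers of $v$ in $\tilde H$ and $H$ are $Z$ and $M$. The form $\cF_v$ is diagonal in an eigenbasis of $\sm(v)$, and $v$ is determined by $(\sm(v),\cF_v)$. The zeros of $\det$ on $\mathbb P(\Pi_v)$ form an $M$-torsor.
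\end{lemma}

\begin{proof}
Over $\bar F$ we have $W=\mathfrak{sl}_3$. With indices modulo $3$, put
\[e=\sum s_iE_{i,i+1},\qquad e'=\sum s_i'E_{i+1,i},\qquad t_i=s_is_i',\qquad t_1+t_2+t_3=0.\]
Then $v=e\wedge e'$ lies in $\cC$, and
\[[e,e']=\mathrm{diag}(t_i-t_{i-1}),\qquad \cF_v=-\sum s_{i-1}s_i'\xi_i^3,\]
\[\det(xe+ye')=s_1s_2s_3x^3+s_1's_2's_3'y^3.\]
Such a $v$ is regular exactly when $t_1t_2t_3\ne0$. For given non-zero $t_i$, the diagonal torus is transitive on these $v$. The stabilizer in $\SL_3$ of $v$, and also of $(\sm(v),\cF_v)$, consists of the diagonal matrices whose entries are cube roots of unity. This proves the lemma for the conjugates of these $v$. They form a subset of dimension $10$ of the regular locus. It is closed in that locus, being defined by the condition that, in an eigenbasis of $\sm(v)$, the plane $\Pi_v$ meets both $\langle E_{i,i+1}\rangle$ and $\langle E_{i+1,i}\rangle$. Hence it is the whole regular locus.
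\end{proof}

We write $g(v)\in H^1(F,M)$ for the class of the torsor in Lemma \ref{orbits}.

\subsection{A section}
Let $f=rx^3+bx^2y+2cxy^2+dy^3$ have discriminant $\Delta\neq0$. Identify $K$ with column vectors by means of the basis
\begin{equation}\label{basis}
\epsilon_1=1,\qquad \epsilon_2=r\alpha^2+b\alpha+c,\qquad \epsilon_3=r\alpha.
\end{equation}
The form $\beta(\xi,\xi')=\operatorname{Tr}(\xi\xi'/f_x(\alpha,1))$ has Gram matrix $J_r$, and multiplication by $\alpha$ has matrix
\[m_f=\begin{pmatrix}0&-d&-c\\0&0&1\\1/r&-c/r&-b/r\end{pmatrix}.\]
Put $\sigma(f)=e_f\wedge e_0$, where
\[e_f=\sw_r(-2c,\,0,\,2bd-2c^2,\,6,\,-2b,\,0,\,3d,\,0),\qquad e_0=\sw_r(0,0,0,0,0,\tfrac16,0,0).\]
Multiplying out shows that $\sigma(f)\in\cC$ and that
\begin{equation}\label{section}
\sm(\sigma(f))=m_f+\frac b{3r},\qquad r\det(xe_f+ye_0)=-2\Delta x^3+\tfrac12xy^2.
\end{equation}
We also have
\begin{equation}\label{Fsigma}
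\cF_{\sigma(f)}(\xi)=\frac{\beta(\xi^2,\xi)}{\sj r}.
\end{equation}
Indeed, both sides are diagonal, and they agree to first order at $\xi=1$.

Now fix $r$. For regular $v$ put $\Delta(v)=r^4\disc P_v$, and choose $f$ so that $f(x,1)$ is a translate of $rP_v(x)$. By (\ref{section}) and Lemma \ref{orbits},
\begin{equation}\label{disc}
\disc\big(r\det(xe+ye')\big)=\Delta(e\wedge e').
\end{equation}
Let $\chi(v)\in H^1(F,Z)$ be the class of the torsor $\{h\in\tilde H:h\sigma(f)=v\}$. It does not depend on the translate $f$, because (\ref{section}) and (\ref{Fsigma}) describe $\sigma(f)$ intrinsically in terms of $K$. Since $g(\sigma(f))=0$, the class $\chi(v)$ lifts $g(v)$, and the pair $(P_v,g(v))$ determines the $H(F)$-orbit of $v$. Over $\bQ$ every class in $H^1(\bQ,Z)$ is of the form $\chi(v)$. This follows from the Hasse principle for $\tilde H$ \cite[Chapter 6]{PR}, as $H^1(\bR,Z)=0$.

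When $[f]$ and $g(v)$ are soluble over $\bQ_\nu$, put $\lambda_\nu(r,v)=\lambda_\nu(f,\chi(v))$. The torsors involved vary algebraically with $(r,v)$, so solubility and $\lambda_\nu$ are locally constant. Let $\partial:H(\bQ_\nu)\to H^1(\bQ_\nu,\bZ/3)$ be the coboundary map. Then $\chi(hv)=\chi(v)+\partial h$, and (\ref{shift}) gives
\begin{equation}\label{character}
\ee(\lambda_\nu(r,hv))=\psi_{r,\nu}(h)\,\ee(\lambda_\nu(r,v)),\qquad \psi_{r,\nu}(h)=\ee(-\inv_\nu(\partial h,r)).
\end{equation}
For $r\in\bQ^\times$ the product $\psi_r=\prod_\nu\psi_{r,\nu}$ is a character of $H(\bA)$, trivial on $H(\bQ)$ and on the image of $\tilde H(\bA)$. The map $\partial$ is surjective at every finite place. Hence \emph{$\psi_r$ is non-trivial unless $r$ is a cube}.

\subsection{Triality}
Over $\bar F$ we have $\operatorname{Lie}G=\mathfrak{sl}_3\oplus\operatorname{Sym}^3\oplus(\operatorname{Sym}^3)^*$. This is the eigenspace decomposition of an outer automorphism $\tau$ of $G$ of order three which fixes $H$ (see \cite{CEKT}). Conjugation of $\bQ(\sj)$ interchanges the last two summands and also their eigenvalues, so $\tau$ is defined over $\bQ$. It preserves $\cC$, and it preserves $G(\bZ_p)$ and $\wedge^2\bZ_p^8$ for $p\notin S$.

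The group $H$ is a maximal connected subgroup of $G$. Indeed, an intermediate Lie algebra would act irreducibly on $W$ and have a non-zero abelian ideal, which is impossible.

The maps $\sm$ and $\cF$ are projections onto two of the summands. Thus $\tau$ fixes $\sm(v)$ and multiplies $\cF_v$ by a primitive cube root of unity $\zeta$. In an eigenbasis, the three elements of $H$ taking $v$ to $\tau v$ are $\mathrm{diag}(\zeta,1,1)$ and its permutations, and Galois permutes them as it permutes the roots of $f$. Therefore
\[\{g(v),g(\tau v),g(\tau^2v)\}=g(v)+\{0,[f],-[f]\}.\]
Call $v\in\cC(\bQ)$ \emph{generic} if $P_v$ is irreducible and $\det$ has no non-trivial rational zero on any of the planes $\Pi_{\tau^iv}$. Then $v$ is generic if and only if $[f]$ and $g(v)$ are linearly independent.

\section{Integral planes}\label{integral}

In this section $p\notin S$ and $r\in\bZ_p\setminus\{0\}$. Put $L_r=\sw_r(\bZ_p^8)$, and let $\cU_{r,p}$ be its stabilizer in $H(\bQ_p)$. We call $v$ \emph{integral} if $v\in\wedge^2L_r$. The form $r\det$ is integral on $L_r$.

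\begin{proposition}\label{local}
Let $v\in\cC(\bQ_p)$ be regular.
\begin{enumerate}[{\rm(i)}]
\item If $v$ is integral, then $rP_v$ has a translate in $\bZ_p[x]$.
\item Suppose that $\ord_p\Delta(v)\in\{0,1\}$. The set of $h\in H(\bQ_p)$ with $h^{-1}v$ integral is a single coset of $\cU_{r,p}$ if $rP_v$ has a translate in $\bZ_p[x]$ and $g(v)$ is unramified. Otherwise it is empty.
\item If $v$ is integral and $\ord_p\Delta(v)\le1$, then $\lambda_p(r,v)=0$.
\item We have $\vol\cU_{r,p}=|r|_p^3(1+O(p^{-2}))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cO$ be the completed maximal unramified extension of $\bZ_p$, and let $F$ be its fraction field. Put $V=\cO^3$ and $V^+=V+\cO\epsilon_3/r$, which is the dual of $V$ for $J_r$. Let $L^+$ be the lattice of matrices
\begin{equation}\label{block}
e=\begin{pmatrix}A&u\\ w^{t}/r&-\tr A\end{pmatrix},\qquad A\in\mathrm M_2(\cO),\quad u,w\in\cO^2.
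\end{equation}
For a unit $t$, let $L^{(t)}\subset L^+$ be defined by $w\equiv t(u_2,-u_1)\pmod r$. Then $L_r\otimes\cO=L^{(1)}$. Let $\Gamma_0\subset\GL_3(\cO)$ be the stabilizer of $V^+$, and put
\[\Gamma_1=\{h\in\SL_3(\cO):h\epsilon_3\equiv\epsilon_3\pmod r\}.\]
When $p\nmid r$ all the $L^{(t)}$ equal $L^+$. When $p\mid r$, a check on block diagonal and block unipotent matrices shows that $h\in\Gamma_0$ preserves $L^+$ and takes $L^{(t)}$ to $L^{(t')}$, with $t'=th_{33}^3/\det h$. In both cases $\Gamma_1$ preserves $L^{(1)}$.

Let $v=e\wedge e'$ with $e,e'\in L^{(t)}$. For $\bar\xi\in\cO^2$ we have $w\cdot\bar\xi\equiv t\det(\bar\xi,u)\pmod r$. This has two consequences. First, $uw'^t-u'w^t$ is congruent to the scalar $t\det(u,u')$ modulo $r$. Hence, for some scalar $n$, the matrix $m=\sm(v)-n$ satisfies $mV\subset V^+$. It follows that $r\det(x-m)$ is integral. If $e,e'\in L_r$ we may take $n\in\bQ_p$, which proves (i). Second, expand $\cF_v$ along the last row. We find that $r\cF_v$ is integral and that its terms involving $\xi_3$ vanish modulo $r$. In terms of the associated trilinear form,
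\begin{equation}\label{Fint}
r\cF_v(V,V,V^+)\subset\cO.
\end{equation}

Now suppose that $v$ is integral over $\cO$ and that $\ord_p\Delta(v)\le1$. Let $f(x,1)$ be any integral translate of $rP_v$. We claim that
\begin{equation}\label{claim}
\emptyset\ne\{h\in\SL_3(F):v=h\sigma(f)\}\subset\mu_3\Gamma_1.
\end{equation}
The elements (\ref{basis}) span an order $R_f$ of discriminant $\Delta(v)$, which is therefore maximal. Comparing these bases shows that two integral translates differ by a shift in $\cO$. So we may assume that $f(x,1)=r\det(x-m)$. Both $rm$ and $r\operatorname{adj}(m)$ are integral, so $V$ is an $R_f$-module, and it is free of rank one. Hence $m=h_1m_fh_1^{-1}$ with $h_1\in\GL_3(\cO)$. As $h_1V^+=V+mV\subset V^+$, we have $h_1\in\Gamma_0$.

Put $v_1=h_1^{-1}v$. By Lemma \ref{orbits} and (\ref{Fsigma}), $\sj r\cF_{v_1}(\xi)=\beta(\delta\xi^2,\xi)$ for some $\delta\in R_f\otimes F$ of norm one. By (\ref{Fint}) we have $\beta(\delta,V^+)\subset\cO$, so $\delta\in R_f$, and thus $\delta$ is a unit. The ring $R_f$ has a factor $\cO$, so $\delta^{-1}$ has a cube root $h_2\in R_f^\times\subset\Gamma_0$ of norm one. Then $v=h_1h_2\sigma(f)$, and we may rescale $h_1h_2$ to have determinant one. Since $Z(F)\subset R_f^\times$, every $h$ in (\ref{claim}) lies in $\Gamma_0$.

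This proves the claim if $p\nmid r$, so let $p\mid r$. The matrices $e_f,e_0$ are independent in $L^+/pL^+$, so $he_f,he_0$ is a basis of $\Pi_v\cap L^+$. As $v$ is integral, this lattice lies in $L^{(1)}$. Thus $he_0$ lies in both $L^{(1)}$ and $L^{(h_{33}^3)}$, and its block $u$ is primitive. Hence $h_{33}^3\equiv1\pmod r$, which proves (\ref{claim}).

By (\ref{claim}), the stabilizer of $L^{(1)}$ in $\SL_3(F)$ is $\mu_3\Gamma_1$. Its identity component $\Gamma_1$ is therefore stable under the Frobenius $\mathrm{Fr}$ of $\tilde H$. The map $Z(F)\to M(F)$ is onto, since $M(F)=0$ when $p\mid\Delta(v)$. So any element of $H(F)$ taking one integral point of the orbit to another comes from $\Gamma_1$. This gives the uniqueness in (ii).

If $v=h\sigma(f)$ is rational and $h\in\Gamma_1$, then $\chi(v)$ is the unramified class of $z=h^{-1}\mathrm{Fr}(h)\in Z(F)\cap\Gamma_1$. Conversely, every unramified class in $H^1(\bQ_p,M)$ is represented by such a $z$, and Lang's theorem provides $h$. This proves (ii).

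If $p\mid r$, the $R_f$-module $V^+/V$ is supported at one prime $\mathfrak p$, and $z$ acts trivially on it. Hence $\chi(v)_K$ is unramified and is trivial on the factor of $K$ at $\mathfrak p$. Since $p\ge11$, there are $x,y\in\bZ_p$ for which $f(x,y)$ is the cube of a unit. Then $x-\alpha y$ generates $R_f+\alpha R_f=V^+$. So it is a unit away from $\mathfrak p$, and everywhere if $p\nmid r$. This proves (iii).

Finally, $\cU_{r,p}$ is hyperspecial if $p\nmid r$. If $p\mid r$ it is isomorphic to $\Gamma_1^{\mathrm{Fr}}$. The group $\Gamma_1$ comes from a smooth model of $\SL_3$ whose Lie algebra has colength $3\ord_pr$ in $\mathfrak{sl}_3(\cO)$, and whose special fibre is connected with reductive quotient $\SL_2$. The volume is therefore $|r|_p^3(1-p^{-2})$.
\end{proof}

At primes whose square divides the discriminant, a crude bound will be enough. We use the fact, which follows from \cite{DW}, that a cubic \'etale $\bQ_p$-algebra has
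\begin{equation}\label{orders}
O\big((i+1)^{O(1)}p^{i/3}\big)\quad\text{orders of index }p^i.
\end{equation}

\begin{lemma}\label{mult}
Let $v\in\cC(\bQ_p)$ be regular, let $i=\lfloor\frac12\ord_p\Delta(v)\rfloor\ge1$, and let $j\ge0$. Consider the cosets $h\cU_{r,p}$ such that $h^{-1}v$ is primitive in $\wedge^2L_r$ and $\Pi_v\cap hL_r$ contains some $e$ with $\ord_p(r^2\det e)=j$. Their number is $O(i^{O(1)}p^{i/3})$ if $j\le1$, and $O(i^{O(1)}p^{i/3+O(j)})$ in general.
\end{lemma}

\begin{proof}
On $\Lambda=\Pi_v\cap hL_r$ the form $r\det$ is integral, of discriminant $\Delta(v)$. By (\ref{orders}) there are $O(i^{O(1)}p^{i/3})$ such lattices $\Lambda$. Fix $\Lambda$ and $e\in\Lambda$. Note that $\ord_pr\le j$.

Work over $\bZ_p[\sj]$, where $H$ splits. The coset is determined by the pair $(hV,hV^+)$ up to homothety, together with the parameter $t$ modulo $r$. By (\ref{block}), both lattices are stable under $re'$ and $re'^2$ for every $e'\in\Lambda$. Also $e^3=\det e$.

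Suppose that $j=1$. Then one of $re$ and $re^2$ is a uniformizer of a totally ramified cubic field, so the pair has $O(1)$ possibilities. If moreover $p\mid r$, then $r\det e$ is a unit. The block $u$ of $e$ is then primitive, so $e$ determines $t$.

In general, $hV$ has index $p^{O(j)}$ in a fractional ideal of the maximal order of the algebra generated by $e$. Given that ideal, there are $p^{O(j)}$ cosets. Two lattices stable under $r\Lambda$ at distance $n$ in the building make $r\Lambda$ block triangular modulo $p^{\lceil n/2\rceil}$. The ternary cubic form $\det(z-re')=z^3-r^3\det e'$, with $e'\in\Lambda$, is then reducible to this modulus. Its discriminant is a unit multiple of $(r^8\Delta(v))^2$, so $n\ll i+j$. This leaves $O((i+j)^2)$ ideals up to homothety.
\end{proof}

\section{Counting planes in the cusp}\label{cusp}

For an adelic vector $x$ put $\|x\|=\prod_\nu\|x_\nu\|_\nu$, using the standard norms on $W$ and $\wedge^2W$. For $\gamma\in G(\bA)$ put
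\[\hgt(\gamma)=\max\{\|\gamma^{-1}x\|^{-1}:0\ne x\in W(\bQ)\}.\]
Let $q\le X^{O(1)}$ be divisible by the primes in $S$. We call $\gamma$ \emph{moderate of level $q$} if $\gamma_p\in G(\bZ_p)$ for $p\nmid q$ and $\prod_\nu\|\gamma_\nu\|_\nu\le X^{O(1)}$. Then $\tau(\gamma)$ is moderate too. Let $\cH\subset[H]$ be defined by $\hgt(h)\le X^{C}$, where $C$ is any fixed constant.

Given a moderate $\gamma$, choose $\kappa\in\bQ^\times$ so that, for every $p$, the form $N=\kappa\det$ is integral and primitive modulo $Q$ on $\gamma_p\bZ_p^8$. For $h\in H(\bA)$, every rational isotropic line has a generator $e$, unique up to sign, with $(h\gamma)_p^{-1}e$ primitive for all $p$. We attach to the line the integer $y=N(e)$. Write $y^\sharp$ for the powerful part of $y$.

\begin{lemma}\label{mass}
Let $\gamma$ be moderate of level $q$, and let $0<t\le X^{O(1)}$. Then
\[\int_{\cH}\#\{\bQ e:\ Q(e)=0,\ \det e\ne0,\ \|(h\gamma)^{-1}e\|\le t\}\,dh\ll X^\ep t^6.\]
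The same holds if each line has weight $(y^\sharp\gcd(y,q))^{\eta_0}$, for a small absolute constant $\eta_0>0$.
\end{lemma}

\begin{proof}
Fix $y$ with $0<|y|\le X^{O(1)}$. The variety $\mathcal Z_y=\{Q=0,\ N=y\}$ is homogeneous under $H$, with invariant form $de/(dQ\,dN)$. The stabilizer of a rational point $e$ is a maximal torus $\bT$, whose Artin $L$-function is $L(s)=\zeta_{\bQ[e]}(s)/\zeta(s)$. Let $D_p(y)$ be the volume of the primitive vectors of $\gamma_p\bZ_p^8$ on $\mathcal Z_y$. Let $D_\infty(y)$ be the volume of the real points with $\|\gamma_\infty^{-1}e\|\le t$.

We unfold the integral, as in the mass formula of Siegel and Weil \cite{Weil}. The Tamagawa number of $\bT$ is $O(1)$, as is the number of rational orbits in an adelic orbit \cite{Ono}. If $\det e$ is not a cube, then $\bT$ is anisotropic, and $y$ contributes
\[\ll L(1)\,D_\infty(y)\prod_pL_p(1)^{-1}D_p(y).\]
For $p\nmid qy$ we have $D_p(y)=p^{-6}\#H(\bF_p)/\#\bT(\bF_p)=L_p(1)(1+O(p^{-2}))$. Since $L(1)\ll X^\ep$, the contribution is
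\begin{equation}\label{densities}
\ll X^\ep D_\infty(y)\prod_{p\mid qy}D_p(y).
\end{equation}

If $\det e$ is a cube, then $\bT$ has split rank one. Scale $e$ so that $\det e=1$. The operator $\operatorname{ad}(\sj e)$ on $W$ has simple eigenvalues $\pm3$, with rational eigenvectors $n_\pm$, on which $\bT$ acts by opposite non-trivial characters. Its eigenprojections are fixed polynomials in $\operatorname{ad}(\sj e)$, so $\|h^{-1}n_+\|\,\|h^{-1}n_-\|\le X^{O(1)}$. On $\cH$ each factor is at least $X^{-C}$. The integration over $[\bT]$ is thus confined to a set of volume $O(\log X)$, and (\ref{densities}) holds again.

The measure $de/dQ$ on the cone $Q=0$ is $G$-invariant, so $\int D_\infty(y)\,dy\ll t^6$. Scaling gives $D_\infty(s^3y)\ge s^3D_\infty(y)$ for $0<s\le1$. Hence $D_\infty(y)\ll t^6/|y|$. Similarly $D_p(y)$ is unchanged when $y$ is multiplied by the cube of a unit. Hence
\[D_p(y)\ll|y|_p^{-1}\pi_p(\ord_py),\]
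where $\pi_p(j)$ is the proportion of primitive isotropic vectors of $\gamma_p\bZ_p^8$ with $p^j\mid N$. So (\ref{densities}) is $\ll X^\ep t^6\prod_{p\mid y}\pi_p(\ord_py)$.

Since $N$ is primitive modulo $Q$, the usual sublevel estimate for polynomials gives $\pi_p(j)\ll\min(p^{-1},p^{-\eta_1j})$ for $j\ge1$, with $\eta_1>0$ absolute. If $p\nmid q$, then $Q=N=0$ is the nilpotent cone, which is reduced, so also $\pi_p(2)\ll p^{-2}$. The weighted sum over $y$ is therefore bounded by an Euler product over $p\le X^{O(1)}$, with factors $1+O(1/p)$ for $p\nmid q$ and $O(1)$ for $p\mid q$. This is $O(X^\ep)$.
\end{proof}

For $\gamma\in G(\bA)$ and $v\in\cC(\bQ)$, define $\ell$ and $\rho_0,\rho_1,\rho_2$ by
\[\ell^2=\|\gamma^{-1}v\|,\qquad \ell\rho_i=\min\{\|\tau^i(\gamma)^{-1}e\|:0\ne e\in\Pi_{\tau^iv}(\bQ)\}.\]
By Minkowski's theorem, $\rho_i\ll1$. The line $\bQ v$ and the three minimizing lines determine a rational Borel subgroup of $G$. Up to bounded factors, $\ell^2$ and the $\ell\rho_i$ are the four fundamental weights evaluated on the corresponding Iwasawa component of $\gamma^{-1}$. In particular,
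\begin{equation}\label{height}
\hgt(\gamma)\ll\max(\ell,\ell^{-1},\rho_0^{-1},\rho_1^{-1},\rho_2^{-1})^{O(1)}.
\end{equation}

\begin{lemma}\label{planes}
Let $\gamma$ be moderate, let $X^{-O(1)}\le\ell_0\le X^{O(1)}$ and let $0<\rho\ll1$. Define $\ell$ and $\rho_i$ using $h\gamma$. Then
\[\int_{[H]}\#\{v\in\cC(\bQ)/\bQ^\times\text{ generic}:\ \ell\asymp\ell_0,\ \min_i\rho_i\le\rho\}\,dh\ll X^\ep\max(1,\ell_0)^{10}\rho^{1/2}.\]
\end{lemma}

\begin{proof}
We have $\tau^i(h\gamma)=h\tau^i(\gamma)$. For generic $v$, the minimizing vectors $e$ have $\det e\ne0$, so $\|h^{-1}e\|\gg1$ by the product formula. By (\ref{height}), only $h\in\cH$ contribute, for a suitable $C$.

Applying $\tau$, we may assume that $\rho_0\le\rho_1,\rho_2$. Restrict the $\rho_i$ to dyadic ranges and fix the minimizing line in $\Pi_v$. Its stabilizer has a Levi factor of type $\SL_4$, so the Borel subgroups in it correspond to the full flags in a lattice of rank four. Writing the simple roots in terms of fundamental weights, we see that our flags have Gram--Schmidt lengths $b_1,\dots,b_4$ with
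\[b_1/b_2\asymp\rho_1^2,\qquad b_2/b_3\asymp\frac{\ell}{\rho_0\rho_1\rho_2},\qquad b_3/b_4\asymp\rho_2^2.\]
A lattice with one such flag has $O(\prod_j\max(1,b_1/b_j))$ vectors of length $O(b_1)$. Passing to the quotient by the first vector and repeating, we find that the number of flags is
\[\ll\prod_{i<j}\max(1,b_i/b_j)\ll\prod_{\pm,\pm}\max\big(1,\ell\rho_0^{-1}\rho_1^{\pm1}\rho_2^{\pm1}\big)\ll\max(1,\ell_0)^4\rho_0^{-5}.\]
By Lemma \ref{mass}, the integral of the number of lines is $\ll X^\ep(\ell_0\rho_0)^6$. We multiply these bounds and sum over the dyadic ranges.
\end{proof}

A real binary cubic form of discriminant $\Delta\neq0$ can be written as $f=|\Delta|^{1/4}f_\pm\circ A$, with $A\in\SL_2(\bR)$ and $f_\pm$ a fixed form of discriminant $\pm1$. Let $\rho(f)$ be the length of a shortest non-zero vector of $A\bZ^2$; it is well defined up to a bounded factor. Let $n(\Delta)$ be the number of classes in $H^1(\bQ,M)$ unramified outside $S$. Let $\mathcal D(X)$ be the set of integers $\Delta$ with $0<|\Delta|\le X$ which are squarefree outside $S$ and have bounded valuations at $S$.

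\begin{proposition}\label{weak}
As $f$ runs over the $\SL_2(\bZ)$-classes of irreducible integral forms with discriminant in $\mathcal D(X)$, we have
\[\sum_{\rho(f)\le\rho}n(\disc f)\ll X^{1+\ep}\rho^2.\]
Moreover, $\sum_{\Delta\in\mathcal D(X)}n(\Delta)^2\ll X^{1+\ep}$.
\end{proposition}

\begin{proof}
We may assume that $|\disc f|\asymp X$ and $\rho(f)\asymp\rho$. Put $B=X^{1/4}$. Each class has $\gg\rho^{-2}$ representatives for which $f'=B^{-1}f(x/\rho,\rho y)$ is bounded, and these have $1\le|r|\ll B\rho^3$. The box in question contains $O(X)$ integral forms, so there are $O(X\rho^2)$ classes.

Among the classes $g$ counted by $n(\Delta)$, those which are trivial at $S$ form a subgroup of bounded index. So it suffices to count pairs $(f,g)$ with $g$ trivial at $S$, unramified elsewhere, and independent of $[f]$. By Lemma \ref{brauer} and Section \ref{param}, each pair gives a generic $v$. Only $O(1)$ pairs give the same $r$ and the same orbit $H(\bQ)v$.

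Fix $r$ and put $r'=r/(B\rho^3)$. Let $\gamma_p=a(r)$ for all $p$, and $\gamma_\infty=a(r')$. At $p\notin S$ the point $v$ is conjugate to an integral point, which is primitive by (\ref{disc}). At $p\in S$ it is conjugate to $\sigma(f)$, and over $\bR$ to $\rho^{-2}\sigma(f')$. So for some $h\in H(\bA)$, the vector $(h\gamma)^{-1}v$ has norm $1$ at $p\notin S$, norm $\asymp1$ at $p\in S$, and norm $\asymp\rho^{-2}$ at infinity.

The set of such $h$ has volume $\gg|r'/r|^3=(B\rho^3)^{-3}$. Outside $S$ this follows from Proposition \ref{local}(iv). At the other places, consider the elements of $\mathfrak{su}(J_r)$ with entries $O(1)$ and third column $O(|r|_\nu)$, where $r$ is replaced by $r'$ at infinity. They form a set of volume $\gg|r|_\nu^3$, and by the block form (\ref{block}) they act boundedly in the coordinates $\sw_r$.

Now apply Lemma \ref{planes} with $\ell_0=1/\rho$ and no restriction on the $\rho_i$. It shows that there are $\ll X^\ep(B\rho^3)^3\rho^{-10}$ pairs for each $r$. Summing over $r$ proves the first bound. The second follows from the first, because $n(\Delta)$ is comparable to one plus the number of irreducible classes whose discriminant is that of $\bQ(\sqrt\Delta)$.
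\end{proof}

\section{Proof of Theorem \ref{CT}}

Let $\eta>0$ be a small absolute constant, and let $\ep$ be small in terms of $\eta$. Put
\[B=X^{1/4},\qquad T=X^\eta,\qquad R=BT^3.\]
All exponents of $T$ below are independent of $\eta$.

\subsection{Fibring by the leading coefficient}
If $f(\theta)\ne0$, let $f^\theta=f\circ A$, where $A\in\SL_2$ has first column $\theta$. This form is well defined up to translation. We identify forms up to translation with pairs $(r,P)$, where $r$ is the leading coefficient and $P$ is monic of trace zero.

For $\nu\in S\cup\{\infty\}$, choose a smooth compactly supported function $\Psi_\nu\ge0$ on the pairs with $r\ne0$ and $P$ separable, as follows. For $p\in S$, the integral $\int_{\bQ_p^2}\Psi_p(f^\theta)\,d\theta$ is $1$ if $f$ is soluble and $-\disc f/108\in\cK_p$, and is $0$ otherwise. At infinity, the integral is $\varpi(|\disc f|/108)$ if the sign is the one prescribed by $\cK$, and is $0$ otherwise. Such functions are obtained by dividing a suitable bump function by its orbital integral. For $p\notin S$, put $\Psi_p(f)=1$ if $f$ has an integral translate and $p^2\nmid\disc f$, and put $\Psi_p(f)=0$ otherwise.

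For $k\in\cK$ and $0\ne[f]\in\cS(k)$, put
\[\Psi(f)=\frac1{c_ST^2}\sum_{0\ne\theta\in\bQ^2}\Psi_\infty\big((f/B)^{\theta/T}\big)\prod_p\Psi_p(f^\theta),\qquad c_S=\prod_{p\notin S}(1-p^{-2}).\]
By compactness and strong approximation, we may choose the representative $f$ so that $n_0f$ is integral, where $n_0$ is fixed and supported on $S$. The sum is then over vectors of bounded denominator and bounded content, primitive outside $S$, in an ellipse of area $O(T^2)$. Hence $\Psi(f)\ll1$. When $\rho(f)\ge T^{-1/4}$, M\"obius inversion gives $\Psi(f)=\varpi(|k|/X)+O(T^{-1/2})$. By Proposition \ref{weak}, we may replace $\varpi(|k|/X)$ by $\Psi(f)$ in both sums of Theorem \ref{CT}, with error $O(X^{1+\ep}T^{-1/2})$.

There are $O(R)$ values $r=f(\theta)$ that occur. They satisfy $|r|\asymp R$, are integral outside $S$, and have bounded valuations at $S$. For $\nu\in S\cup\{\infty\}$, choose a smooth $\xi_\nu\ge0$, compactly supported on the regular points of $\cC(\bQ_\nu)$, such that $\int_{H(\bQ_\nu)}\xi_\nu(h^{-1}v)\,dh=1$ whenever $P_v$ occurs in the support of $\Psi_\nu$. Define $\Phi_r=\prod_\nu\Phi_{r,\nu}$ on $\cC(\bA)$ by
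\[\Phi_{r,\nu}(v)=\begin{cases}
\mathbf 1[v\text{ is primitive in }\wedge^2L_r]&\text{if }\nu=p\notin S,\\
\xi_p(v)\,\Psi_p(r,P_v)\,\mathbf 1[g(v)\text{ is soluble}]\,\ee(\lambda_p(r,v))&\text{if }\nu=p\in S,\\
\xi_\infty(T^2v)\,\Psi_\infty(r/R,P_{T^2v})&\text{if }\nu=\infty.
\end{cases}\]
Let $\gamma_r\in G(\bA)$ be $a(r)$ at $p\notin S$ and $1$ elsewhere. Put $\cU_r=\prod_{p\notin S}\cU_{r,p}$, so that $\vol\cU_r\asymp R^{-3}$. Let $s(v)$ be the largest integer prime to $S$ whose square divides $\Delta(v)$. Then, for large $X$,
\begin{equation}\label{period}
c_ST^2\sum_{k\in\cK}\ \sideset{}{^*}\sum_{f,g}\Psi(f)\,\ee(\langle f,g\rangle)
=\sum_r\frac1{\vol\cU_r}\int_{[H]}\psi_r(h)\sum_{\substack{v\text{ generic}\\ s(v)=1}}\Phi_r(h^{-1}v)\,dh.
\end{equation}
To see this, unfold the right side. The rational stabilizers are trivial, since $\Delta(v)$ is not a square. By Section \ref{param}, the pairs $(r,H(\bQ)v)$ that contribute correspond to the triples $([f],\theta,g)$ on the left. By Proposition \ref{local} and (\ref{character}), the local orbital integral is $\Psi_\nu\cdot\ee(\lambda_\nu(r,v))$, multiplied by $\vol\cU_{r,p}$ when $\nu=p\notin S$. Now apply Lemma \ref{brauer}(ii); its sign disappears on replacing $g$ by $-g$. The same identity holds for the untwisted sum, with $|\Phi_r|$ in place of $\psi_r\Phi_r$.

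Since $XT^2=R^4T^{-10}$, we must show that (\ref{period}) is $o(R^4T^{-10})$ and that its untwisted version is $O(R^4T^{-10})$.

\subsection{Removing the cusp}\label{trunc}
If $\Phi_r(h^{-1}v)\neq0$, then $\ell\asymp1/T$ with respect to $h\gamma_r$. Only $O(1)$ multiples of a given $v$ contribute. By (\ref{height}) there is a $C_0$ such that $\hgt(h\gamma_r)>T^{C_0}$ implies $\min\rho_i\le T^{-22}$. Let $\Xi:[G]\to[0,1]$ be smooth and $G(\hat\bZ)$-invariant, with bounded Lie derivatives, equal to $1$ where $\hgt\le T^{C_0}$ and to $0$ where $\hgt\ge2T^{C_0}$. By Lemma \ref{planes}, we may insert $\Xi(h\gamma_r)$ in (\ref{period}), with error $O(X^\ep R^4T^{-11})$. On the support of $\Xi$, at most $T^{C_1}$ points $v$ contribute, for some constant $C_1$.

\subsection{The squarefree sieve}
Let $U_1$ be a large fixed power of $T$, and let $U_2$ be a large fixed power of $U_1$. We claim that, with $\Xi$ inserted and absolute values taken, the generic $v$ with $s(v)>U_2$ would contribute $O(X^\ep R^4T^{-11})$ to the right side of (\ref{period}).

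The $r$ whose powerful part outside $S$ exceeds $U_1$ contribute $O(R^4T^{C_1}U_1^{-1/2})$. For the other $r$, apply Lemma \ref{mass} to $\gamma_r$, with $q$ the product of the primes in $S$ and the numerator of $|r|$. By (\ref{section}), $\kappa/r$ is a unit outside $S$. Let $\bQ e$ be the minimizing line in $\Pi_v$, and let $y$ be the attached integer. The terms with $y^\sharp\gcd(y,q)>U_1$ contribute $O(X^\ep R^4T^{C_1}U_1^{-\eta_0})$. Both bounds are acceptable.

In the remaining terms, the exponents $j_p=\ord_p(r^2\det e)=\ord_p(ry)$, for $p\notin S$, satisfy $\prod_{j_p\ge2}p^{j_p}\le U_1^3$. We unfold, using Proposition \ref{local} for $p\nmid s(v)$ and Lemma \ref{mult} for $p\mid s(v)$. Each pair $(r,H(\bQ)v)$ with $s(v)=s$ then contributes $O(X^\ep s^{1/3}U_1^{O(1)})$.

It remains to count these pairs. The classes $[f]$ and $g(v)$ are unramified outside $S$ and the primes dividing $s$. By Proposition \ref{weak}, there are $O(X^{1+\ep}s^{-2})$ triples $(\Delta(v),[f],g(v))$. By Proposition \ref{local}(i), the vector $\theta$ is primitive outside $S$ in a lattice of covolume one on which $f$ is integral. By (\ref{orders}) there are $O(s^{1/3+\ep})$ such lattices, and each contains $O(T^2)$ admissible $\theta$. The total contribution is therefore
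\[\ll X^{1+\ep}T^2U_1^{O(1)}\sum_{s>U_2}s^{-4/3}\ll X^\ep R^4T^{-10}U_1^{O(1)}U_2^{-1/3}.\]
This proves the claim. We may thus replace the condition $s(v)=1$ by the weight
\[\sum_{d\mid s(v),\ d\le U_2}\mu(d).\]
For squarefree $d$ prime to $S$, let $\Phi_{r,d}$ be $\Phi_r$ restricted by the conditions $p^2\mid\Delta(v)$ for $p\mid d$. By (\ref{disc}), these are congruence conditions modulo $p^2$ relative to $L_r$.

\subsection{Equidistribution}
Fix a relatively compact open neighbourhood $\Omega$ of $1$ in $G(\bA)$. Since $G$ and $\tilde H$ are simply connected and $H$ is maximal in $G$, we have the following case of \cite[Theorem 1.5]{EMMV}. The hypotheses on $\cE$ bound the Sobolev norm of \cite[Appendix A]{EMMV}.

\begin{theorem}[Einsiedler, Margulis, Mohammadi, Venkatesh]\label{emmv}
There is a constant $\kappa_0>0$ with the following property. Let $A\ge2$. Let $\cE$ be a smooth function on $[G]$, supported where $\hgt\le A$, invariant under a principal congruence subgroup of level at most $A$, and with Lie derivatives $O(A)$ of each fixed order. Then for all $\gamma\in G(\bA)$,
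\[\int_{[\tilde H]}\cE(h'\gamma)\,dh'=\int_{[G]}\cE+O\Big(A^{O(1)}\vol\{h'\in\tilde H(\bA):\gamma^{-1}h'\gamma\in\Omega\}^{\kappa_0}\Big).\]
\end{theorem}

For $\gamma=h\gamma_r$ with $h\in H(\bA)$, the volume in the error term is $O(R^{-3+\ep})$, by Proposition \ref{local}(iv). For $d\le U_2$, the function
\[\cE_{r,d}(\gamma)=\Xi(\gamma)\sum_{v\in\cC(\bQ)}\Phi_{r,d}(\gamma_r\gamma^{-1}v)\]
satisfies the hypotheses with $A=T^{O(1)}$. If $\eta$ is small enough, the error is $O(T^{-11}U_2^{-1})$. The image of $\tilde H(\bA)$ is normal in $H(\bA)$, and $\psi_r$ is trivial on it. Averaging over it first, we obtain
\begin{equation}\label{equi}
\int_{[H]}\psi_r(h)\,\cE_{r,d}(h\gamma_r)\,dh=\int_{[H]}\psi_r\cdot\int_{[G]}\cE_{r,d}+O(T^{-11}U_2^{-1}).
\end{equation}
The main term vanishes unless $r$ is a cube, and only $O(R^{1/3})$ of our $r$ are cubes. Hence
\begin{equation}\label{allv}
\sum_r\frac1{\vol\cU_r}\sum_{d\le U_2}\mu(d)\int_{[H]}\psi_r(h)\,\cE_{r,d}(h\gamma_r)\,dh\ll R^4T^{-11}.
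\end{equation}

We also use (\ref{equi}) with $\psi_r$ replaced by $1$ and with non-negative test functions $\Phi$. The group $G(\bQ)$ is transitive on $\cC(\bQ)$, and the stabilizer has no non-trivial characters. Unfolding gives
\begin{equation}\label{mean}
\int_{[G]}\sum_{v\in\cC(\bQ)}\Phi(\gamma^{-1}v)\,d\gamma=\int_{\cC(\bA)}\Phi
\end{equation}
for an invariant measure on $\cC(\bA)$. Its real factor is the Liouville measure, which is homogeneous of degree $5$. For $\Phi(v)=|\Phi_r(\gamma_rv)|$, the integral is therefore $O(T^{-10})$. Together with \S\ref{trunc}, this shows that the untwisted version of (\ref{period}) is $O(R^4T^{-10})$, which is the second assertion of Theorem \ref{CT}.

\subsection{Non-generic planes}
The sum (\ref{allv}) includes the non-generic $v$. It remains to show that they contribute $o(R^4T^{-10})$.

For $p\notin S$, let $\delta_p$ be the proportion of primitive points of $\cC\cap\wedge^2L_r$ with $p^2\mid\Delta(v)$. By (\ref{section}), $\Delta$ is not identically zero modulo $p$, so $\delta_p\ll1/p$. The coordinate ring of $\cC$ is factorial \cite{VP}, so the irreducible factors of $\disc P_v$ are $H$-invariant. Restricting to the section $\sigma$ and using Lemma \ref{orbits}, we see that they are polynomials in the coefficients of $P_v$. Hence $\disc P_v$ is irreducible on $\cC$, and $\delta_p\ll p^{-2}$ for $p\nmid r$.

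If $v$ is regular but not generic, then one of the four cubics $P_v$ and $\det|_{\Pi_{\tau^iv}}$ has a rational root. Each of these cubics has geometric monodromy group $S_3$ over $\cC$. Indeed, its discriminant is not a square, and its cover of roots is connected. For $P_v$ this is seen on the section $\sigma$, and for the others on a single orbit, where the cover is $H\to H/M$. By the Chebotarev theorem, for large $p$ each cubic has a root in $\mathbb P^1(\bF_p)$ at no more than $3/4$ of the points of $\cC(\bF_p)$.

Fix a large integer $J$. For each $r$, take the first $J$ primes which exceed a suitable constant and do not divide $r$; they are $O_J(\log X)$. Having a root over $\bQ_p$ is an $H(\bQ_p)$-invariant property. So for each of the four cubics we may majorize by imposing on $|\Phi_{r,d}|$ the existence of a root modulo these primes. Apply Theorem \ref{emmv} and (\ref{mean}), and sum over $d\le U_2$. The non-generic $v$ contribute
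\[\ll R^3T^{-10}\Big(\frac45\Big)^J\sum_r\prod_{p\mid r}\big(1+O(1/p)\big)+O_J(R^4T^{-11})\ll\Big(\frac45\Big)^JR^4T^{-10}+O_J(R^4T^{-11}).\]
Since $J$ is arbitrary, this completes the proof of Theorem \ref{CT}. \qed

\section{Proof of Theorems \ref{MT} and \ref{MT2} and Corollary \ref{cor}}

\subsection{Elementary families}
Let $\cK$ be an elementary family. The local factors of $c(k)$ are locally constant, and equal to $1$ at primes outside $S$. After subdividing $\cK$, we may assume that $c(k)=c$ on it. By \cite[Theorem 5]{BES}, the average of $\#\Sel_\phi(E_k)$ is $1+c$, and $\#\Sel_\phi(E_k)=c\,\#\cS(k)$ for all but finitely many $k\in\cK$. With finitely many exceptions, the first map in (\ref{exact}) is also injective.

The pairing on $\cS(k)$ is alternating, and its kernel is the image of $\Sel_3(E_k)$; see \cite{Cas} and \cite[Theorem 3]{Fis}. There are $4\,\#\cS(k)-3$ linearly dependent pairs. Therefore
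\[\#\Sel_3(E_k)=c\sum_{f,g\in\cS(k)}\ee(\langle f,g\rangle)=4\,\#\Sel_\phi(E_k)-3c+c\sideset{}{^*}\sum_{f,g\in\cS(k)}\ee(\langle f,g\rangle).\]
By Theorem \ref{CT}, the smoothly weighted average of $\#\Sel_3(E_k)$ is $4(1+c)-3c=4+c$. Since $\#\Sel_3(E_k)\ge0$, the same holds with a sharp cutoff. This proves Theorem \ref{MT2} for elementary families.

\subsection{Acceptable sets}
The squarefree integers form two elementary families. By the second assertion of Theorem \ref{CT},
\[\sum_{\substack{|k_0|\le X\\ k_0\text{ squarefree}}}\#\cS(k_0)^2\ll X.\]
Write $k=k_0s^2$ with $k_0$ squarefree. The isogeny Selmer groups for $k$ and for $k_0$ lie in the same cohomology groups, and their local conditions differ only at primes dividing $6s$. Since $c(k_0)$ is bounded, both $\#\Sel_\phi(E_k)$ and $\#\cS(k)$ are $O(s^\ep\,\#\cS(k_0))$. Hence
\begin{equation}\label{tail}
\sum_{\substack{|k|\le X\\ s\ge s_0}}\big(\#\Sel_\phi(E_k)+\#\cS(k)\big)^2\ll Xs_0^{-1/2}.
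\end{equation}
By (\ref{exact}), the same bound holds for the sum of $\#\Sel_3(E_k)$. The members of an acceptable set with $s<s_0$ form a finite disjoint union of elementary families. Letting $s_0\to\infty$ proves Theorem \ref{MT2}. Theorem \ref{MT} now follows from \cite[Theorem 1]{BES}. \qed

\subsection{Proof of Corollary \ref{cor}}
Put $n=\#\Sel_\phi(E_k)$, which is a power of $3$. We discard the $k$ for which $E_k$ or $E_{-27k}$ has rational $3$-torsion; they have density zero. If the pairing on $\cS(k)$ vanishes, then
\[\#\Sel_3(E_k)=n^2/c\ge(4n-3)/c.\]
The right side has average $4+1/c$, and by (\ref{tail}) it has bounded second moment. If the $k$ with non-zero pairing had lower density zero, the average of $\#\Sel_3(E_k)$ would be at least $4+1/c$. Since $c<1$, this contradicts Theorem \ref{MT2}. \qed

\end{document}
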